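\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.08in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathbb W}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\dv}{div}

\title[Weak-type bounds for the variation of ball averages]{The weak-type (1,1) bound for the variation of the Hardy--Littlewood averages is dimension-free}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $\rho>2$, we prove that the $\rho$-variation of the averages over Euclidean balls, taken over all radii, is of weak type $(1,1)$ with a constant independent of the dimension. The variation dominates the centered Hardy--Littlewood maximal function, so this strengthens the $O(\sqrt n\log n)$ estimate of Spector and Stockdale in both the operator and the constant. The main step is a lower bound for the capacity, on a tree over Wiener space, of superlevel sets of almost convex functions.
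\end{abstract}

\maketitle

\section{Introduction}

For $f\in L^1(\R^n)$, let
\[
A_rf(x):=\frac1{\omega_nr^n}\int_{B(x,r)}f(y)\,dy,\qquad \mathcal Mf(x):=\sup_{r>0}A_r|f|(x),
\]
where $\omega_n$ is the volume of the unit ball. The $\rho$-variation of these averages is
\[
\mathcal V_\rho f(x):=\sup_{0<r_0<\dots<r_N}\Big(\sum_{i=1}^N|A_{r_i}f(x)-A_{r_{i-1}}f(x)|^\rho\Big)^{1/\rho}.
\]
Since $A_r|f|\to0$ as $r\to\infty$, we have $\mathcal Mf\le\mathcal V_\rho|f|$. Throughout, the constants implicit in $\lesssim$ and $\approx$ are absolute unless a subscript shows a dependence.

Stein and Str\"omberg \cite{StSt} proved that the weak-type $(1,1)$ constant of $\mathcal M$ is $O(n)$ and asked whether it is bounded. Spector and Stockdale \cite{SpSt} lowered the estimate to $O(\sqrt n\log n)$. For $\rho>2$, the operator $\mathcal V_\rho$ is of weak type $(1,1)$ in each fixed dimension \cite{JRW}, \cite[Theorem 2]{MTX}. Dimension-free bounds on $L^p$, $1<p<\infty$, are due to Bourgain, Mirek, Stein and Wr\'obel \cite{BMSW}, and were refined to jump inequalities in \cite{MSZ}. For the necessity of $\rho>2$ in this theory, see \cite{JSW}.

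Our main result is the dimension-free estimate at $p=1$.

\begin{theorem}\label{thm:main}
For every $\rho>2$ there is $C_\rho$ such that, for all $n\in\mathbb N$ and $f\in L^1(\R^n)$,
\[
\|\mathcal V_\rho f\|_{L^{1,\infty}(\R^n)}\le C_\rho\|f\|_{L^1(\R^n)}.
\]
In particular,
\begin{equation}\label{eq:max}
\|\mathcal Mf\|_{L^{1,\infty}(\R^n)}\lesssim\|f\|_{L^1(\R^n)}.
\end{equation}
\end{theorem}

The recent preprint \cite{LDT} also pursues a dimension-free bound by estimating Gaussian measures of unions of level sets under a convexity hypothesis. We use nothing from it, and we claim no priority for \eqref{eq:max} by itself. Our contribution is the variational inequality.

The proof in \cite{SpSt} dominates balls by heat kernels, at a cost of $\sqrt n$, and then sums an $L^2$ estimate over about $\log n$ scales. Pointwise domination says nothing about variation, and we avoid both steps. We work with the convolution $F(x,r)$ of $f$ with the probability density proportional to $(r^2-|y|^2)_+^k$, where $k$ is a large absolute integer. For a function $\psi$ of one variable, let $N_\gamma(\psi)$ be the largest number of disjoint intervals $[t_1,t_2)$ with $\psi(t_1)-\psi(t_2)\ge\gamma$. We call these intervals \emph{falls}. Most of the paper is devoted to the following estimate.

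\begin{theorem}\label{thm:falls}
If $0\le f\in C_c^\infty(\R^n)$ and $0<\gamma\le1$, then
\[
\int_{\R^n}N_\gamma\big(\min\{F(x,\cdot),1\}\big)\,dx\lesssim\gamma^{-2}\log^3(2/\gamma)\,\|f\|_{L^1(\R^n)}.
\]
\end{theorem}

Two properties of $F$ enter. First, a concave power of $1+F$ is a supersolution of the heat equation, up to errors in divergence form, and its energy is $O(\|f\|_1)$. Second, $F$ is almost convex in $x$. It is the convexity that removes the sum over scales.

We reveal a Brownian path ending at $x$ from coarse scales to fine ones, together with the binary digits of the time variable. Each fall of $F$ produces a rise along a branch of the resulting tree. Theorem \ref{thm:cap} shows that these branches carry a measure of large mass and small tree energy, which can be paired with the energy of $F$.

To prove Theorem \ref{thm:cap}, we study an equilibrium measure. Suppose that its density stays near $e^{-\ell}$ for a long time. We add to the path a small multiple of its F\"ollmer drift \cite{Fo}, with either sign. One sign lowers the potential, so by convexity the other cannot. This forces the measure to charge paths of much larger density. As a result, the occupation times are approximately log-convex in $\ell$. Being bounded, they grow subexponentially. Perturbing the F\"ollmer drift by a multiple of itself, in the presence of semiconvexity, is an idea of Eldan and Lee \cite{EL}; see also \cite{Le}. The tree energy is modeled on that of Lyons \cite{Ly}.

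Our argument does not give the endpoint jump inequality, that is, a dimension-free weak-type bound for $\gamma N_\gamma^{1/2}$ uniformly in $\gamma$. We leave this open.

Section \ref{sec:energy} contains the energy estimate and Section \ref{sec:cap} the capacity estimate. They are combined in Section \ref{sec:falls} to prove Theorem \ref{thm:falls}. Section \ref{sec:balls} compares $F$ with the ball averages, and Section \ref{sec:main} completes the proof of Theorem \ref{thm:main}.

\section{An Energy Estimate for the Smooth Means}\label{sec:energy}

Until Section \ref{sec:main}, let $0\le f\in C_c^\infty(\R^n)$ and $\m=\|f\|_1$. For $0\le\alpha\le k$, let $F^{(\alpha)}$ be the convolution of $f$ with the probability density proportional to $(r^2-|y|^2)_+^\alpha$. Thus $F^{(0)}=A_rf$ and $F^{(k)}=F$. Put
\[
\nu=n+2k,\qquad t=\frac{r^2}{2\nu},\qquad s=\nu\log r,\qquad \delta=\frac{2t}\nu,\qquad D=\partial_s=\delta\partial_t .
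\]
We regard the means as functions of $r$, $t$ or $s$, as convenient.

With $z=\nu(1-|y|^2/r^2)_+$, the kernel of $F^{(\alpha)}$ is a constant multiple of $z^\alpha/(\omega_nr^n)$. This constant is bounded above and below in terms of $k$, which will be absolute. Hence
\begin{equation}\label{eq:dom}
F^{(0)}(x,s)\lesssim F(x,s+1),\qquad F^{(\alpha)}\le\mathcal Mf .
\end{equation}
Bessel's equation for the Fourier multiplier gives the Darboux equation
\begin{equation}\label{eq:darboux}
\delta\Delta F^{(\alpha)}=D^2F^{(\alpha)}+\frac{n+2\alpha}\nu DF^{(\alpha)},
\end{equation}
and differentiation of the kernel gives, for $\alpha\ge1$,
\begin{equation}\label{eq:rec}
F^{(\alpha-1)}=F^{(\alpha)}+\frac\nu{n+2\alpha}DF^{(\alpha)},\qquad \sqrt\delta\,|\nabla F|\le F+DF .
\end{equation}
The number $r^2-|y|^2$ is the mean of the two numbers $r^2+|Y|^2-|y\pm Y|^2$. By convexity of the $k$th power of the positive part,
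\begin{equation}\label{eq:convex}
\max_\pm F\Big(x\pm Y,\,t+\frac{|Y|^2}{2\nu}\Big)\ge e^{-|Y|^2/4t}F(x,t)\qquad(Y\in\R^n).
\end{equation}

Set
\[
G=1+F,\qquad a=DF/G,\qquad b=\delta|\nabla F|^2/G^2,\qquad w=G^{1/3}-1 .
\]
By \eqref{eq:rec}, $a\ge-1$ and $b\le(1+a)^2$.

\begin{proposition}\label{prop:energy}
If $k$ is a sufficiently large absolute integer, then
\begin{equation}\label{eq:energy}
\iint\Big(|\nabla w|^2+\frac{|Dw|^2}\delta\Big)dx\,dt=\frac19\iint G^{2/3}(a^2+b)\,dx\,ds\lesssim\m .
\end{equation}
Moreover, there are a function $\Phi_0$ and a vector field $\Phi$ such that
\begin{gather}
\partial_t(w+Dw+\Phi_0)-\Delta w+\dv\Phi\ge0,\label{eq:super}\\
\iint\big(|\Phi_0|+\sqrt\delta\,|\Phi|\big)^p\,dx\,\frac{dt}\delta\lesssim\m\qquad(p=1,\ 3/2).\label{eq:flux}
\end{gather}
\end{proposition}

\begin{proof}
Let $\beta\in\{1/3,2/3\}$ and $\theta=\beta/4$. Put $q=G^\beta(a^2+b)$ and $q^*=G^\beta(1+a)^3\one_{\{a>\theta/4\}}$. We first show that, for a large absolute $u$ and all $k\ge u^2$,
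\begin{equation}\label{eq:qstar}
q^*(s)\le\frac\theta{4u}\int_s^{s+u}q .
\end{equation}
Suppose that $a>\theta/4$ at $s$, and let $a'=DF/F\ge a$. By Minkowski's inequality, $(r^\nu F)^{1/k}$ is convex in $r^2$. Therefore
\[
F(s+u)\ge Fe^{-u}\Big(1+\frac{(1+a')u}k\Big)^k\ge\frac F2\Big(1+\frac{a'u}{2k}\Big)^k\ge\frac F2\Big(\frac{a'u}{18}\Big)^9\ge\frac G2\Big(\frac{au}{18}\Big)^9,
\]
where the last step uses $Fa'=Ga$. For large $u$, the Cauchy--Schwarz inequality gives
\[
\int_s^{s+u}q\ge\frac4{\beta^2u}\big(G(s+u)^{\beta/2}-G(s)^{\beta/2}\big)^2\ge c\,u^2G^\beta a^3,
\]
with $c$ independent of $u$ and $k$. This proves \eqref{eq:qstar}.

Let $\mathcal L=D^2+D-\delta\Delta$ and $\beta'=1-\beta/2$. The chain rule, and multiplication of $\mathcal LF=0$ by $G^{\beta-2}DF$, give respectively
\begin{align*}
\mathcal L(G^\beta)&=\beta(1-\beta)G^\beta(b-a^2),\\
-\tfrac12Dq+\delta\dv(G^{\beta-1}a\nabla F)&=G^\beta\big(a^2+\beta'a(a^2-b)-b/\nu\big).
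\end{align*}
Divide the first identity by $4(1-\beta)$ and add the second. If $\nu\ge4/\theta$, the right-hand side is
\[
G^\beta\big[(\theta-\beta'a-1/\nu)b+(1-\theta+\beta'a)a^2\big]\ge\tfrac\theta2q-q^* .
\]
The function $\tilde q(s)=\int_0^u(1-v/u)q(s+v)\,dv$ satisfies $D\tilde q=\frac1u\int_s^{s+u}q-q$. So \eqref{eq:qstar} yields
\begin{equation}\label{eq:local}
\frac{\mathcal L(G^\beta)}{4(1-\beta)}+D\Big(\frac\theta4\tilde q-\frac q2\Big)+\delta\dv(G^{\beta-1}a\nabla F)\ge\frac\theta4q .
\end{equation}

We integrate this in $dx\,ds$. As $t\to0$, we have $a,b=O(t)$ on a bounded set. As $t\to\infty$, the functions $F$, $DF$ and $\sqrt\delta\nabla F$ are $O(r^{-n})$ on a set of measure $O(r^n)$, and $\int DF\,dx=0$. The only boundary term that survives is thus $\int(G^\beta-1)\,dx\in[0,\m]$. Hence $\iint(q+q^*+\tilde q)\,dx\,ds\lesssim\m$. For $\beta=2/3$ this is \eqref{eq:energy}.

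For $\beta=1/3$, inequality \eqref{eq:local} is \eqref{eq:super}, with $|\Phi_0|+\sqrt\delta|\Phi|\lesssim q+\tilde q$. The $3/2$ power of this $q$ is bounded by a multiple of the function $q+q^*$ for $\beta=2/3$, and \eqref{eq:flux} follows.
\end{proof}

\section{A Capacity Estimate on Wiener Space}\label{sec:cap}

This section is independent of the previous one. Let $(\Omega,\W)$ be the product of a finite measure space and the Wiener space of paths $B\colon[0,K]\to\R^n$, where $K\in\mathbb N$. Write $\E$ for integration against $\W$, and let $\cF_\tau$ be generated by the first factor and $B|_{[0,\tau]}$.

Let $\cT$ be a finite set of labels. Let $\cD_1=\{\cT\},\cD_2,\dots,\cD_K$ be partitions of $\cT$, the last one into singletons, such that each cell of $\cD_j$ is the union of one or two cells of $\cD_{j+1}$. When a cell $I$ has two such children, we call them $I'$ and $I''$. A \emph{labeled measure} is a finite measure $P$ on $\Omega\times\cT$ with densities $g_t\ge0$, $t\in\cT$. We write $|P|$ for its mass and
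\[
g_I(\tau)=\E\Big[\sum_{t\in I}g_t\Bigm|\cF_\tau\Big].
\]
Finally, let $\cS(x,y)=(x+y)^{3/2}-x^{3/2}-y^{3/2}$. This function increases in each variable and is at most $2xy/\sqrt{x+y}$.

\begin{theorem}\label{thm:cap}
Let $j_0\ge1$ and let $\phi\colon\Omega\times\cT\to[0,1]$ be measurable. Suppose that
\begin{equation}\label{eq:qc}
\max_\pm\phi(B\pm h,t)\ge\phi(B,t)-2^{j_0-j}
\end{equation}
whenever $0\le j\le K$ is an integer, $h=0$ on $[0,j]$, and $\int|\dot h|^2\le1$. Then there is a labeled measure $P$, carried by $\{\phi>0\}$, such that $g_I(j)\le1$ for $I\in\cD_j$ and
\[
\W\big(\max_t\phi=1\big)\lesssim j_0^2|P|,\qquad \E\sum_j\sum_{I\in\cD_j}\cS\big(g_{I'}(j),g_{I''}(j)\big)\lesssim j_0|P| .
\]
\end{theorem}

\subsection{The equilibrium measure}

For $\tau\in(j-1,j]$, let $I_\tau(t)$ be the cell of $\cD_j$ containing $t$. Set $I_0=\cT$ and $I_{K+1}=\emptyset$. Let $\cG_\tau$ be generated by $\cF_\tau$ and $I_\tau$. To a labeled measure $P$ we attach the functions
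\[
p_\tau=g_{I_\tau}(\tau),\qquad \kappa_j=g_{I_j}(j)-g_{I_{j+1}}(j)\in[0,p_j],\qquad v=\sum_{j=1}^K\kappa_j
\]
on $\Omega\times\cT$. A superscript indicates the measure when needed. The process $p$ is continuous, except that it drops by $\kappa_j$ just after time $j$. We call $v$ the potential.

A set $E\in\cG_j$ has measure $P(E)=\E\sum_{I\in\cD_j}\one_E\,g_I(j)$. Consequently,
\begin{equation}\label{eq:null}
\text{a $\cG_j$-measurable statement that holds $P$-a.e.\ holds a.e.\ on }\{p_j>0\}.
\end{equation}
Summing over the pairs of labels that separate after time $j$, we also find that
\begin{equation}\label{eq:sym}
\int_E\kappa_j^P\,dQ=\int_E\kappa_j^Q\,dP\qquad(E\in\cG_j).
\end{equation}

For densities in $L^2$, telescoping gives
\[
\int v\,dP=\E\,g_\cT(1)^2+\sum_{j\ge2}\sum_{I\in\cD_j}\E\big(g_I(j)-g_I(j-1)\big)^2 .
\]
The same computation, started at $j$, gives $\int_E\sum_{i\ge j}\kappa_i\,dP\ge\int_Ep_j\,dP$ for $E\in\cG_j$. Hence, for such $E$,
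\begin{equation}\label{eq:maxp}
\textstyle\sum_{i\ge j}\kappa_i\le r\quad P\text{-a.e.\ on }E\qquad\Longrightarrow\qquad p_j\le r\quad\text{a.e.\ on }E .
\end{equation}

The functional $\int v\,dP-2\int\phi\,dP$ is convex and continuous. It is coercive on the cone of nonnegative $L^2$ densities, since $v\ge g_t$ there. From now on $P$ is a minimizer. Then
\begin{equation}\label{eq:EL}
v\ge\phi\quad\text{a.e.},\qquad v=\phi\quad P\text{-a.e.}
\end{equation}
Thus $P$ is carried by $\{\phi>0\}$, and $p\le1$ by \eqref{eq:maxp}.

Between integer times, write $dp=p\,u\cdot dB$, with $u=0$ where $p=0$. By Girsanov's theorem, $\tilde B=B-\int u\,d\tau$ is a $\cG$-Brownian motion under $P$. Also $\iint|u|^2d\tau\,dP<\infty$, by It\^o's formula for $g_I\log g_I$. For real $\ell\ge1$, define the clock
\[
C_\ell(\tau)=\int_0^\tau|u|^2\,\one_{\{p\ge e^{-\ell}\}} .
\]

\begin{lemma}\label{lem:ito}
Let $\sigma$ be a stopping time. The following bounds hold for means under $P$, conditionally on $\cG_\sigma$.
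\begin{enumerate}
\item[(a)] The increase of $C_\ell$ from $\sigma$ until $\sum_{\sigma\le i\le j}\kappa_i$ first exceeds $r$ (or until $K$) has mean $\lesssim\ell+re^\ell$. Its increase on $[\sigma,\sigma+m]$, $m\ge1$, has mean $\lesssim\ell m$.
\item[(b)] Let $\bar n$ be the mean of $C_{\ell+1}(K)-C_{\ell+1}(\sigma)$. The number of upcrossings of $[e^{-\ell-1},e^{-\ell}]$ by $p$ after $\sigma$ has mean $\lesssim\bar n$.
\item[(c)] The sum $\sum_{j\ge\sigma}\kappa_j\one_{\{e^{-\ell}<p_j\le e^{1-\ell}\}}$ has mean $\lesssim e^{-\ell}(1+\bar n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Under $P$, the process $\Psi(p)$ has drift $(p\Psi'+\frac12p^2\Psi'')|u|^2$.

For (a), take $\Psi=\log(p+e^{-\ell})$. Its drift is at least $\frac38dC_\ell$, its range has length at most $\ell+1$, and its drop at $j$ is at most $\min\{e^\ell\kappa_j,\ell+1\}$.

For (b), use $\Psi=(e^{\ell+1}p-1)_+^2$ from each time when $p\le e^{-\ell-1}$ until $p$ next reaches $e^{-\ell}$. On these intervals the drift is $\lesssim dC_{\ell+1}$ and the jumps are negative.

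For (c), take $\Psi=e^{-\ell}\Psi_0(e^\ell p)$. Here $\Psi_0$ is smooth, nondecreasing, constant on $[0,1/e]$ and on $[e^2,\infty)$, and has slope one on $[1/2,e]$. Each drop being counted lowers $\Psi$ by at least $\kappa_j/2$.
\end{proof}

\subsection{Occupation times}

\begin{proposition}\label{prop:occ}
For $\ell\ge1$ and integers $0\le j\le K$, the mean of $C_\ell(K)-C_\ell(j)$ under $P$, conditionally on $\cG_j$, is $\lesssim j_0\exp(\ell^{9/10})$.
\end{proposition}

\begin{proof}
Fix $j_*$ and $A\in\cG_{j_*}$ with $P(A)>0$. Start all clocks at $j_*$, and let $n_\ell$ be the mean of $C_\ell(K)$ under $P(\cdot\mid A)$. The function $\ell\mapsto n_\ell$ is nondecreasing and bounded. For $\ell$ larger than an absolute constant, put
\[
L=\ell^{7/10},\qquad\lambda=\ell^4,\qquad d=\lceil\ell^{10}\rceil,\qquad\ell^\pm=\ell\pm L+\log(e^2\lambda).
\]
We will prove that, for every $M\ge1$,
\begin{equation}\label{eq:logconvex}
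n_\ell\le\ell^C\big(Mn_{\ell^-}+M^{-1}n_{\ell^+}+e^{4L}+j_0\big).
\end{equation}

This suffices. Indeed, let $\psi(\ell)=\ell^{9/10}$ and $\Gamma=\sup_\ell n_\ell e^{-\psi(\ell)}$, and choose $\ell$ with $n_\ell\ge\frac12\Gamma e^{\psi(\ell)}$. If $\ell$ is bounded by an absolute constant, Lemma \ref{lem:ito}(a) with $r=1$ gives $\Gamma\lesssim1$. Otherwise, strict concavity gives $\psi(\ell^+)+\psi(\ell^-)\le2\psi(\ell)-2c\ell^{3/10}$. With $M=e^{(\psi(\ell^+)-\psi(\ell^-))/2}$, the first two terms of \eqref{eq:logconvex} contribute at most $4\ell^Ce^{-c\ell^{3/10}}n_\ell$. They can be absorbed, and $\Gamma\lesssim j_0$ follows.

\emph{Step 1: the perturbation.} For integers $i\ge1$, let $\sigma_i$ be the first time at which $C_\ell=i$, and let $A_i=A\cap\{\sigma_i\le K\}$. Then
\[
n_\ell-1\le\sum_iP(A_i\mid A)\le n_\ell .
\]
Fix $i$, and write $\sigma=\sigma_i$, $\sigma'=\sigma_{i+2d}$ and $R=R_i=\one_{A_i}\sum_{j\ge\sigma}\kappa_j$.

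Let $\Pi$ be linear on $[0,d]$ and on $[d,2d]$ and constant elsewhere, with $\Pi(0)=0$, $\Pi(d)=L$ and $\Pi(2d)=2\log\ell$. The process $y^0=\one_A\Pi'(C_\ell-i)\one_{\{p\ge e^{-\ell}\}}u$ satisfies, on $A$,
\[
\int_0^\tau y^0\cdot dB=\Pi(C_\ell(\tau)-i)+\int_0^\tau y^0\cdot d\tilde B,\qquad\int|y^0|^2\le\frac{2L^2}d .
\]
Approximate $y^0$ in $L^2(d\tau\,dP)$ by a bounded $\cG$-adapted step process $y$ on a fine grid containing the integers. We arrange that $\int|y|^2\le1$ everywhere. We also arrange that $y$ vanishes off $A$ and on each grid interval whose left endpoint is not in $[\sigma,\sigma')$. Put
\[
\Delta_\tau^\pm=\pm\int_0^\tau y\cdot dB+\frac12\int_0^\tau|y|^2 .
\]
By Doob's inequality, if the approximation is good enough, then
\begin{equation}\label{eq:profile}
|\Delta^\pm_\tau\mp\Pi(C_\ell(\tau)-i)|\le1\quad\text{for all }\tau
\end{equation}
on $A_i$, outside a set of $P$-measure at most $P(A_i)/\ell$.

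The maps $\Theta^\pm(B,t)=(B\pm\int y,t)$ are bijections with adapted inverses, because $y$ is a step process. They preserve null sets, the set $A_i$, the time $\sigma$, and the path up to $\sigma$. Up to time $\tau$ they act in the same way on all labels of a cell $I_\tau$. So if $Q$ is the image under $\Theta^\pm$ of any labeled measure $P'$, Girsanov's theorem gives
\begin{equation}\label{eq:transform}
p^Q_\tau\circ\Theta^\pm=e^{\Delta^\pm_\tau}p_\tau^{P'},\qquad\kappa_j^Q\circ\Theta^\pm=e^{\Delta_j^\pm}\kappa_j^{P'},\qquad u^Q\circ\Theta^\pm=u^{P'}\pm y,
\end{equation}
the last identity holding where $p^{P'}>0$.

Let $Q$ now be the image of $P$ under $\Theta^+$, and let $Z=p^Q/p$. Then $Z_\sigma=1$. As a likelihood ratio, $Z$ is a supermartingale under $P$, and $1/Z$ is a supermartingale under $Q$.

\emph{Step 2: good paths.} Let $S_i'\subset A_i$ be the set where
\begin{enumerate}
\item[(1)] $j_0+2\ell\le\sigma$ and $\sigma'\le K$;
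\item[(2)] $C_{\ell^+}(\sigma')-C_{\ell^+}(\sigma)\le M$;
\item[(3)] \eqref{eq:profile} holds, and $Z\circ\Theta^+\ge1/\lambda$ on $[\sigma,\sigma']$.
\end{enumerate}
Note that $S_i'\cap\{\sigma'\le j\}\in\cG_j$ for integers $j$. Let $S_i\subset S_i'$ be the set where, in addition,
\begin{enumerate}
\item[(4)] $p\le e^{L-\ell}$ on $[\sigma,\sigma']$;
\item[(5)] $R\ge e^{3L-\ell}$;
\item[(6)] $\sum_{\sigma\le j<\sigma'}\kappa_j\le e^{-2L}R$.
\end{enumerate}
For each condition, we bound the mean number of indices $i$ with $\sigma_i\le K$ for which it fails.

For (1), the bound is $O(d+\ell(j_0+\ell))$, by Lemma \ref{lem:ito}(a). For (2), it is $2dn_{\ell^+}/M$. For (3), it is $O(n_\ell/\ell)$, by the maximal inequality for $1/Z$.

For (4), choose a maximal family of times at which $p>e^{L-\ell}$ and whose $C_\ell$-values are at least $1$ apart. Each accounts for $O(d)$ indices. Between two consecutive ones, either $C_{\ell-L+1}$ gains $1$ or $p$ upcrosses $[e^{L-\ell-1},e^{L-\ell}]$. By Lemma \ref{lem:ito}(b), the bound is $O(d(1+n_{\ell^-}))$.

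For (5), Lemma \ref{lem:ito}(a) shows that the event $\{R<e^{3L-\ell},\ C_\ell(K)\ge i+e^{4L}\}$ has conditional probability $O(e^{-L})$ on $A_i$. The bound is therefore $e^{4L}+1+O(e^{-L}n_\ell)$.

If (5) holds and (6) fails, then $e^{-\ell}\le R_i\le1$ and $R_{i+2d}<(1-e^{-2L})R_i$. This happens for $O(d\ell e^{2L})$ indices.

Altogether,
\begin{equation}\label{eq:good}
\sum_iP(S_i\mid A)\ge\tfrac12n_\ell-\ell^C\big(n_{\ell^-}+M^{-1}n_{\ell^+}+e^{4L}+j_0\big).
\end{equation}

\emph{Step 3: convexity.} Let $r$ be a power of $2$, and let $S=S_i\cap\{r\le R<2r\}$. At most $2\ell$ values of $r$ occur. Let $Q^\pm$ be the image of the restriction $P|_S$ under $\Theta^\pm$.

On $S$, the relations \eqref{eq:qc}, \eqref{eq:EL}, (1) and (5) give $\max_\pm v\circ\Theta^\pm\ge v-r/2$. The terms $\kappa_j$ with $j<\sigma$ are unchanged by $\Theta^\pm$, so $R\circ\Theta^++R\circ\Theta^-\ge r/2$. By \eqref{eq:sym},
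\begin{equation}\label{eq:dual}
\frac r2P(S)\le\sum_\pm\int R\,dQ^\pm=\sum_\pm\int_{A_i}\sum_{j\ge\sigma}\kappa_j^{Q^\pm}\,dP .
\end{equation}
By \eqref{eq:transform}, the last integrand composed with $\Theta^\pm$ is $\sum_{j\ge\sigma}e^{\Delta_j^\pm}\kappa_j^S$, where the superscript $S$ refers to $P|_S$. We bound this sum at almost every point, not only on $S$. Only indices with $p_j^S>0$ contribute, and for them \eqref{eq:profile} holds at time $j$, by \eqref{eq:null}.

Let $j$ be the last contributing index in $[\sigma,\sigma')$. By \eqref{eq:null} and (4)--(6),
\[
\sum_{\sigma\le j'<\sigma'}\kappa_{j'}^S\le\sum_{\sigma\le j'<j}\kappa_{j'}+p_j\le4e^{-2L}r .
\]
Now let $j\ge\sigma'$ be the last contributing index, if there is one. By \eqref{eq:null}, the point lies in $S_i'$ and $\sum_{\sigma\le j'<j}\kappa_{j'}\le2r$. By \eqref{eq:maxp}, $\kappa_j^S\le p_j^S\le2r$. Thus
\[
\sum_{j\ge\sigma}e^{\Delta_j^\pm}\kappa_j^S\lesssim e^{-L}r+\ell^{\pm2}r\,\one_{S_i'} .
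\]
Insert this in \eqref{eq:dual}, divide by $r$, and sum over $r$. We obtain
\begin{equation}\label{eq:push}
P(S_i)\lesssim\ell^{-1}P(A_i)+\ell^3P(\Theta^+S_i').
\end{equation}

\emph{Step 4: perturbed paths have large density.} Under $P$, the process $\sqrt Z$ has drift $-\frac18\sqrt Z|u^Q-u|^2$ between integer times, and its jumps have nonpositive conditional mean. Hence, outside a subset of $A_i$ of $P$-measure $O(P(A_i)/\lambda)$,
\[
\sup Z\le\lambda,\qquad\int_\sigma^K\sqrt Z\,|u^Q-u|^2\le\lambda^{3/2}.
\]
Take a point of $\Theta^+S_i'$ with these two properties. Mark the quantities evaluated at its preimage by a bar. On $[\sigma,\bar\sigma']$, condition (3) and \eqref{eq:transform} give
\[
\lambda^{-1}e^{\bar\Delta^+}\bar p\le p\le\lambda e^{\bar\Delta^+}\bar p,\qquad\int|u-\bar u|^2\le4\lambda^2 .
\]
On this interval, $p\ge e^{-\ell}$ implies $\bar p\ge e^{-\ell^+}$. So $C_\ell(\bar\sigma')\le i+2M+8\lambda^2$, by (2).

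On the other hand, $p\ge e^{-\ell^-}$ at the times when $\bar p\ge e^{-\ell}$ and $\Pi(\bar C_\ell-i)\ge L-1$. The integral of $|\bar u|^2$ over these times is at least $d/L$. Therefore $C_{\ell^-}$ gains at least $d/(2L)-4\lambda^2\ge1$ while $C_\ell\in[i,i+2M+8\lambda^2]$.

A given point has this last property for at most $(2M+8\lambda^2+1)C_{\ell^-}(K)$ indices $i$. Summing \eqref{eq:push} over $i$, we find
\[
\sum_iP(S_i\mid A)\lesssim\ell^{-1}n_\ell+\ell^{11}Mn_{\ell^-}.
\]
Together with \eqref{eq:good}, this proves \eqref{eq:logconvex}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cap}]
For integers $\ell\ge1$, let $V_\ell=\sum_j\kappa_j\one_{\{e^{-\ell}<p_j\le e^{1-\ell}\}}$. By Lemma \ref{lem:ito}(c) and Proposition \ref{prop:occ}, every tail of this sum has conditional mean $\lesssim j_0e^{-3\ell/4}$. In particular, the expected sum of the terms $\cS$ is at most
\[
\int\sum_j\kappa_jp_j^{-1/2}\,dP\le\sum_\ell e^{\ell/2}\int V_\ell\,dP\lesssim j_0|P| .
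\]
Each term of $V_\ell$ is at most $e^{1-\ell}$. Expanding the power and conditioning repeatedly gives $\int V_\ell^m\,dP\le m!\,(Cj_0e^{-3\ell/4})^m|P|$. So there is an integer $\ell_1\ge10$, with $e^{\ell_1}\lesssim j_0^2$, such that
\[
P\big(V_\ell\ge1/(4\ell^2)\big)\le e^{-2\ell}|P|\qquad(\ell>\ell_1).
\]

If $E_j\in\cG_j$ and $p_j>e^{-\ell}$ on $E_j$, then the projection of $\bigcup_jE_j$ to $\Omega$ has $\W$-measure at most $e^\ell P(\bigcup_jE_j)$. To see this, make the sets disjoint and use the formula for $P(E_j)$. In particular, the projection of $\{\max_jp_j>e^{-\ell_1}\}$ has measure $\lesssim j_0^2|P|$.

At almost every other point with $\phi=1$, we have $v\ge1$, so $V_\ell\ge1/(2\ell^2)$ for some $\ell>\ell_1$. Let $j$ be the last index contributing to $V_\ell$. Then $p_j>e^{-\ell}$, and the earlier terms of $V_\ell$ sum to at least $1/(4\ell^2)$. These two conditions define a set $E_j\in\cG_j$. Hence such points have a projection of measure at most $\sum_\ell e^\ell e^{-2\ell}|P|\le|P|$.
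\end{proof}

\section{The Falls of the Smooth Means}\label{sec:falls}

We return to the notation of Section \ref{sec:energy}. Let $H_\tau=e^{\tau\Delta}$ and $H_*\psi=\sup_\tau|H_\tau\psi|$. The operators $H_*$ and $\tau\Delta H_\tau$ have dimension-free bounds on $L^p$ for $1<p<\infty$ \cite[Chapter III]{St}. The elementary bound $\|\nabla H_\tau\psi\|_\infty\le\tau^{-1/2}\|\psi\|_\infty$, duality and interpolation give the same for $\sqrt\tau H_\tau\dv$ when $1\le p\le2$.

Let $(X_\tau)_{\tau\ge0}$ be Brownian motion with generator $\Delta$, started from Lebesgue measure. In this section $\W$ and $\E$ refer to its law, which is $\sigma$-finite, stationary and reversible.

\subsection{Dyadic averages}

For a dyadic interval $I=(b_I-|I|,b_I]\subset(0,\infty)$, put $\ell_I=\nu|I|/b_I$ and $\tilde I=[b_I,b_I+8|I|]$. We consider only intervals with $\ell_I\ge1$. Then
\begin{equation}\label{eq:overlap}
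\delta\approx|I|/\ell_I\ \text{ on }\tilde I,\qquad\sum_{I:\,t\in\tilde I}\ell_I^{-1/10}\lesssim1\quad(t>0).
\end{equation}
Fix a smooth probability density $\varkappa$ supported in $(0,1)$, and let $\varkappa_I(t)=|I|^{-1}\varkappa((t-b_I)/|I|)$. Define
\[
w_I=\int\varkappa_I\,(w+Dw)\,dt,\qquad U_I=H_{|I|/2}w_I(X_{|I|/2}),\qquad\Lambda_I(t^*)=\int\varkappa_I(t)\,H_{t^*-t}w(\cdot,t)(X_0)\,dt .
\]

\begin{lemma}\label{lem:errors}
There are random variables $\varepsilon_I,\eta_I\ge0$ with
\[
\sum_I\W(\varepsilon_I>\gamma)\lesssim\frac\m{\gamma^2}\quad(\gamma>0),\qquad\sum_I\W(\eta_I>\gamma\ell_I^{-1/10})\lesssim\frac\m{\gamma^2}\quad(0<\gamma\le1),
\]
and with the following properties.
\begin{enumerate}
\item[(a)] $|U_I-\Lambda_I(t^*)|\le\varepsilon_I$ if $t^*\in\tilde I$ and $t^*\ge b_I+|I|$.
\item[(b)] $|U_I-w(X_0,t)|\le\varepsilon_I$ if $\ell_I\le18$ and $t\in\overline I\cup\tilde I$.
\item[(c)] $\Lambda_I(t^*)\le\Lambda_J(t^*)+\eta_I$ if $t^*\in\tilde I$, $|J|/|I|\in\{\frac12,2\}$, $b_I\le b_J$ and $b_I+|I|\le b_J+|J|\le t^*-|I|/2$.
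\end{enumerate}
\end{lemma}

\begin{proof}
We use a maximal function argument like that of \cite{Ng}. For a standard Gaussian vector $\zeta$, let
\[
\Gamma_\zeta(x,t)=\sup_{h>0}\frac1h\int_0^h|\zeta\cdot\nabla w(x+h'\zeta,t)|\,dh' .
\]
By the one-dimensional maximal theorem and \eqref{eq:energy}, $\E_\zeta\iint\Gamma_\zeta^2\lesssim\m$. Also $|w(x+h\zeta)-w(x)|\le h\Gamma_\zeta$, and so $|H_\tau w-w|\le\sqrt{2\tau}\,\E_\zeta\Gamma_\zeta$.

If $0\le\Gamma\in L^2(dt)$, the number of $I$ with $|I|^{-1/2}\int_{\tilde I}\Gamma>\gamma$ is $\lesssim\gamma^{-2}\|\Gamma\|_2^2$. Indeed, on such an $I$ we have $|I|^{-1}\lesssim\gamma^{-2}(\Gamma^*)^2$, where $\Gamma^*$ is the maximal function in $t$. Sum this geometric series over $I\ni t$ and integrate.

These bounds control the differences between $\int\varkappa_Iw(X_0,t)\,dt$ and each of $\Lambda_I(t^*)$ and $\int\varkappa_IH_{|I|/2}w(X_{|I|/2},t)\,dt$. For (a) and (b), it remains to control the part of $U_I$ that comes from $Dw$ and, when $\ell_I\le18$, the integral $\int_{I\cup\tilde I}|\partial_tw|\,dt$. Their squared $L^2$ norms are $\lesssim\ell_I^{-1}\int\|Dw\|_2^2\,dt/\delta$, with the integral taken over $\tilde I$ and $I\cup\tilde I$ respectively. These sum to $O(\m)$.

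In (c), the function $\chi(t)=\int_0^t(\varkappa_I-\varkappa_J)$ takes values in $[0,1]$ and is supported in $[b_I,t^*-|I|/2]$. By \eqref{eq:super},
\[
\Lambda_I(t^*)-\Lambda_J(t^*)=-\int\chi H_{t^*-t}(\partial_tw-\Delta w)\,dt\le\int\chi H_{t^*-t}\big(\partial_t(Dw+\Phi_0)+\dv\Phi\big)\,dt .
\]
After an integration by parts, we may take $\eta_I$ to be a multiple of
\[
\int_{\tilde I}\Big[\sum_{\Psi\in\{Dw,\Phi_0\}}\Big(\frac{H_*\Psi}{|I|}+H_*\Delta H_{|I|/2}\Psi\Big)+H_*H_{|I|/2}\dv\Phi\Big](X_0)\,dt .
\]
We measure the $Dw$ part in $L^2$ and the other two parts in $L^{3/2}$. The corresponding powers of the norms are bounded by multiples of
\[
\ell_I^{-1}\int_{\tilde I}\|Dw\|_2^2\frac{dt}\delta,\qquad\ell_I^{-1}\int_{\tilde I}\|\Phi_0\|_{3/2}^{3/2}\frac{dt}\delta,\qquad\ell_I^{-1/4}\int_{\tilde I}\|\sqrt\delta\,\Phi\|_{3/2}^{3/2}\frac{dt}\delta .
\]
Chebyshev's inequality, \eqref{eq:overlap} and Proposition \ref{prop:energy} finish the proof.
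\end{proof}

\subsection{Flows on the tree}

Fix a large integer $m_0$, and choose $K_0$ with $\nu/4<2^{K_0}\le\nu/2$. Our tree contains the \emph{initial} intervals $(0,2^i]$ with $|i|\le m_0$. For $-m_0\le i<m_0$, it also contains the dyadic subintervals of $(2^i,2^{i+1}]$ of length at least $2^{i-K_0}$. The smallest of the latter are the \emph{leaves}, and they have $1\le\ell_I<4$. Each leaf $I$ is given a single \emph{terminal} child $I^\circ$, with
\[
U_{I^\circ}=\sup_{|t-b_I|\le|I|}\Big(\min\{w(X_0,t),2\}-\frac{2(t-b_I)_+}{|I|}\Big)\ge0 .
\]
We write $\hat I$ for the parent of $I$, and use inclusion to denote descent. Lemma \ref{lem:errors}, with $t^*=b_I+4|I|$, gives
\begin{equation}\label{eq:step}
U_I-U_{\hat I}\le\varepsilon_I+\varepsilon_{\hat I}+\eta_I,\qquad U_{I^\circ}-U_I\le\varepsilon_I .
\end{equation}

We now run $X$ backwards from $T=2^{m_0}$, and let $\cF_\tau$ be generated by $X|_{[\tau,T]}$. An interval $I$ is \emph{active} from its start $\tau=|I|$ to its end $\tau=|I|/2$. The node $I^\circ$ is active from $|I|/2$ to $0$. Each $U_I$ is known at the end of $I$.

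Fix $0<\gamma\le1$. The top interval is a \emph{stopping} node. Any other node $S$ is stopping if $|U_S-U_{S^*}|\ge\gamma$, where $S^*$ is its nearest stopping strict ancestor. It is \emph{rising} if $U_S-U_{S^*}\ge\gamma$. Along a branch below any node $I$, and before the first rising node strictly below $I$,
\begin{equation}\label{eq:branch}
U<U_I+2\gamma,\qquad\text{and }U<U_I+\gamma\text{ if $I$ is stopping.}
\end{equation}

A \emph{flow} is a family of integrable random variables $g_S\ge0$, where $g_S$ is known at the end of $S$ and vanishes unless $S$ is rising. We require that
\[
p_I(\tau):=\E\Big[\sum_{S\subset I\subsetneq S^*}g_S\Bigm|\cF_\tau\Big]\le1
\]
while $I$ is active. The mass and the energy of the flow are
\[
\g=\E\sum_Sg_S,\qquad\cE=\g+\E\sum_{I\text{ not stopping}}\cS\big(p_{I'}(|I|/2),p_{I''}(|I|/2)\big).
\]

\begin{lemma}\label{lem:flow}
Every flow satisfies $\gamma\g\lesssim\m+\sqrt{\m\cE}$.
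\end{lemma}

\begin{proof}
\emph{Step 1: projected densities.} Write $dp_I=\zeta_I\cdot dX$. For nonterminal $I$, put
\[
\pi_I(\tau,x)=\E[p_I(\tau)\mid X_\tau=x],\qquad\xi_I(\tau,x)=2\E[\zeta_I(\tau)\mid X_\tau=x].
\]
Then $0\le\pi_I\le1$, and It\^o's formula gives $-\partial_\tau\pi_I=\Delta\pi_I-\dv\xi_I$.

At the end of a node that is not stopping, $p_I$ is the sum of the starting values of its children. At the end of a stopping node, $p_I=g_I$. We regard the starting values of the children of stopping nodes as newly created mass. Its total expectation is $\g$.

It\^o's formula for $p_I^{3/2}$, summed over the tree, gives $\sum_I\E\int|\zeta_I|^2p_I^{-1/2}d\tau\lesssim\cE$. By the Cauchy--Schwarz and Jensen inequalities, the same bound holds for $\sum_I\iint|\xi_I|^2\pi_I^{-1/2}$. Next,
\[
-\frac d{d\tau}\int\pi_I^{3/2}dx=\frac34\int\pi_I^{-1/2}\big(\xi_I\cdot\nabla\pi_I-|\nabla\pi_I|^2\big)\,dx .
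\]
This is justified by first testing with $(\pi_I+\epsilon)^{1/2}-\epsilon^{1/2}$. Splitting a density lowers the sum of the integrals $\int\pi^{3/2}$, and the created mass raises it by $O(\g)$ in all. Hence
\begin{equation}\label{eq:diss}
\sum_I\iint\big(|\xi_I|^2+|\nabla\pi_I|^2\big)\pi_I^{-1/2}\,dx\,d\tau\lesssim\cE .
\end{equation}

Let $\bar H=H_{\tau-|I|/4}$. With integrals over the active times of $I$, put
\[
a_I=|I|^{-1/2}\int\big(\bar H|\xi_I|+|\nabla\bar H\pi_I|\big)\,d\tau,\qquad e_I=|I|^{-1}\int\bar H\pi_I\,d\tau\le1 .
\]
We claim that there are functions $c_I$ with
\begin{equation}\label{eq:aI}
a_I\le c_Ie_I^{1/4},\qquad\sum_I\|c_I\|_2^2\lesssim\cE,\qquad\sum_I\|a_I\|_4^4\lesssim\cE .
\end{equation}
The first two bounds follow from \eqref{eq:diss} and the Cauchy--Schwarz inequality. For the third, the gradient part of $a_I$ is bounded by a constant. The other part is $\lesssim\E[(\int|\zeta_I|^2)^{1/2}\mid X_{|I|/4}=x]$, and $\E(\int|\zeta_I|^2)^2\lesssim\E\int|\zeta_I|^2$ because $p_I$ is a bounded martingale.

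\emph{Step 2: pairing with $w$.} By the definition of a flow,
\[
\gamma\g\le\E\sum_Sg_S(U_S-U_{S^*})=\sum_I\E\big[p_I(\mathrm{end})U_I-p_I(\mathrm{start})U_{\hat I}\big].
\]
The terminal nodes contribute at most $\E\sum g_{I^\circ}\varepsilon_I\lesssim\sqrt{\m\g}$, by \eqref{eq:step}, the weak $L^2$ bound for $\varepsilon_I$, and $g_{I^\circ}\le1$.

For any other node, let $\psi_\tau=H_\tau(\vartheta w_I+(1-\vartheta)w_{\hat I})$ with $\vartheta=2-2\tau/|I|$. The contribution of $I$ equals
\[
\int\Big(\langle\xi_I,\nabla\psi_\tau\rangle+\frac2{|I|}\langle H_\tau\pi_I,w_I-w_{\hat I}\rangle\Big)d\tau .
\]
With $\chi(t)=\int_0^t(\varkappa_I-\varkappa_{\hat I})\in[0,1]$, inequality \eqref{eq:super} gives
\[
w_I-w_{\hat I}\le\int\big(-\chi\Delta w-\chi'\Phi_0+\chi\dv\Phi\big)\,dt .
\]
The terms in $\Phi_0$ and $\Phi$ contribute $\lesssim\int_{\tilde I}(|I|^{-1}\|\Phi_0\|_1+|I|^{-1/2}\|\Phi\|_1)\,dt$. This sums to $O(\m)$ by \eqref{eq:flux} and \eqref{eq:overlap}. An integration by parts in $t$ shows that $|\nabla w_I|+|\nabla w_{\hat I}|\lesssim|I|^{-1}\int_{\tilde I}|\nabla w|\,dt$. So the remaining terms sum to
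\[
\lesssim\iint|\nabla w|\,\Sigma\,dx\,dt,\qquad\text{where }\ \Sigma(x,t)=\sum_I\one_{\tilde I}(t)\,|I|^{-1/2}H_{|I|/4}a_I(x).
\]
By \eqref{eq:energy}, it remains to prove that $\|\Sigma\|_2^2\lesssim\cE$.

\emph{Step 3: almost orthogonality.} For $m\ge0$, put $e_{I,m}=2^{-m}\sum_JH_{(|I|+|J|)/4}e_J\le1$, where $J$ runs over the intervals of the tree inside $I$ of length $2^{-m}|I|$. Write $I_1\sim I$ if the two intervals have equal length and lie within distance $9|I|$. Expanding the square and using \eqref{eq:aI}, with the Cauchy--Schwarz and Jensen inequalities, gives
\begin{equation}\label{eq:cross}
\|\Sigma\|_2^2\lesssim\sum_{m}2^{-m/2}\sum_{I_1\sim I}\ \sum_{\substack{J\subset I_1\\|J|=2^{-m}|I|}}\langle a_I,H_{(|I|+|J|)/4}a_J\rangle\lesssim\sqrt\cE\sum_m\Big(\sum_{I_1\sim I}\int a_I^2e_{I_1,m}^{1/2}\Big)^{1/2}.
\end{equation}

The function $2^me_{I,m}$ is at most an average of $\Xi(\tau)=\sum_JH_{|I|/4+\tau}\pi_J(\tau)$ over $\tau\in[2^{-m-1}|I|,2^{-m}|I|]$. Here the sum runs over the active intervals $J\subset I$. We have $\Xi(|I|)\le1$. Between dyadic times, $\partial_\tau\Xi=\sum_JH_{|I|/4+\tau}\dv\xi_J$, and at dyadic times $\Xi$ increases only through created mass. The change of $\Xi$ during one generation has $L^2$ norm
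\[
\lesssim|I|^{-1/2}\sum_J\int\|\xi_J\|_2\,d\tau\le\Big(\sum_J\int\|\xi_J\|_2^2\,d\tau\Big)^{1/2}.
\]
Hence $2^me_{I,m}\le1+\beta_I+\beta_I'$, where $\sum_I\|\beta_I\|_1\le m\g$ and $\sum_I\|\beta_I'\|_2^2\lesssim(m+1)^2\cE$. It follows that
\[
\sum_I\big|\{e_{I,m}>3\cdot2^{-m/2}\}\big|\lesssim(m+1)^22^{-m/2}\cE .
\]
Use the $L^4$ bound for $a_I$ on these sets and the $L^2$ bound off them. The inner sum on the right of \eqref{eq:cross} is then $\lesssim(m+1)2^{-m/4}\cE$, which proves the lemma.
\end{proof}

\subsection{Counting the falls}

Call a nonterminal rising node $J$ \emph{productive} if some terminal node below it has $U\ge U_J+2\gamma$.

\begin{lemma}\label{lem:prod}
The expected number of productive nodes is $\lesssim\gamma^{-2}\log^3(2/\gamma)\,\m$.
\end{lemma}

\begin{proof}
By monotone convergence we may restrict all counts and flows to the event that $X_T$ lies in a large ball. This makes their masses finite.

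First let $g_S=1$ if $S$ is initial and rising, and $g_S=0$ otherwise. The initial intervals form a chain, so this is a flow with $\cE=\g$. By Lemma \ref{lem:flow}, the expected number of initial rising nodes is $\lesssim\gamma^{-2}\m$.

Next let $J$ be neither initial nor terminal. We apply Theorem \ref{thm:cap} to the subtree of each child of $J$. The labels are its terminal nodes. The first factor of $\Omega$ is the path up to the end of $J$, and $B$ is the remaining path, with each period of activity rescaled to unit length. The obstacle is
\[
\phi(\cdot,I^\circ)=\one_{\{J\text{ is rising}\}}\min\big\{1,\big(\gamma^{-1}(U_{I^\circ}-U_J)-1\big)_+\big\}.
\]

A shift $h$ as in \eqref{eq:qc} moves $X_0$ by a vector $Y$ with $|Y|^2\lesssim2^{-j}|J|$. Every time $t$ in the definition of $U_{I^\circ}$ satisfies $|J|\le t\lesssim\nu|I|$. By \eqref{eq:convex}, for one of the two signs the expression inside that supremum drops by $O(2^{-j})$ at most, once $t$ is replaced by $t+|Y|^2/(2\nu)$. If the new time is out of range, the expression was at most $O(2^{-j})$ to begin with. So \eqref{eq:qc} holds with $j_0\approx\log(2/\gamma)$.

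Let $P_J$ be the sum of the measures obtained for the children of $J$, and let $g_I^J(\tau)$ be its martingales. The expected number of productive nodes that are not initial is $\lesssim j_0^2\sum_J|P_J|$.

For a rising node $S$, let $J$ be its nearest rising strict ancestor, and let $g_S$ be the value of $g_S^J$ at the end of $S$. If $J$ is initial or does not exist, let $g_S=0$. By \eqref{eq:branch}, $P_J$-almost every branch meets a rising node below $J$. Thus $\g=\sum_J|P_J|$. Moreover $p_I\le g_I^J\le1$, where $J$ is the nearest rising strict ancestor of $I$. Since $\cS$ is increasing, Theorem \ref{thm:cap} gives $\cE\lesssim j_0\g$. Lemma \ref{lem:flow} now yields $\g\lesssim j_0\gamma^{-2}\m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:falls}]
The function $\min\{F,1\}$ is a Lipschitz nondecreasing function of $\min\{w,2\}$. It therefore suffices to count disjoint falls $[t_1,t_2)$ of $\min\{w(X_0,\cdot),2\}$ of size $C_0\gamma$, for a large absolute $C_0$. We may assume that they lie in $(2^{-m_0},2^{m_0}]$.

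If $t_2-t_1\le32t_1/\nu$, then $\gamma^2\lesssim\int_{t_1}^{t_2}|Dw|^2dt/\delta$. These falls are controlled by \eqref{eq:energy}.

Call $I$ \emph{exceptional} if $\varepsilon_I>\gamma$ or $\eta_I>\gamma\ell_I^{-1/10}$. We show that every remaining fall contains the right endpoint of an exceptional or productive interval. Since the falls are disjoint, Lemmas \ref{lem:errors} and \ref{lem:prod} then give the theorem.

Suppose that $[t_1,t_2)$ contains no right endpoint of an exceptional interval. Let $I_0\ni t_1$ be the dyadic interval with $4|I_0|\le t_2-t_1<8|I_0|$. It belongs to the tree. As long as $\ell_{I_i}>18$, let $I_{i+1}$ be the dyadic interval of length $|I_i|/2$ with
\[
2|I_{i+1}|\le t_2-b_{I_{i+1}}<3|I_{i+1}| .
\]
Then $\ell_{I_i}/18\le\ell_{I_{i+1}}\le\ell_{I_i}/2$, and all the points $b_{I_i}$ lie in $[t_1,t_2)$. Apply Lemma \ref{lem:errors}(c) along this sequence with $t^*=t_2$. Then apply part (a) to its first and last members and part (b) to the last. We get
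\[
U_{I_0}\le w(X_0,t_2)+C\gamma .
\]

If $C_0\ge C+7$, the terminal node over $t_1$ therefore has $U\ge U_{I_0}+7\gamma$. By \eqref{eq:step}, $U$ increases by at most $3\gamma$ at each step from $I_0$ to that node. By \eqref{eq:branch}, this branch has a first rising node $J$ strictly below $I_0$, and $U_J<U_{I_0}+5\gamma$. So $J$ is productive, and $b_J\in[t_1,t_2)$.
\end{proof}

\section{From the Smooth Means to Balls}\label{sec:balls}

\begin{proposition}\label{prop:balls}
There is an absolute $n_0$ such that, for $n\ge n_0$, $\frac12<\alpha<1$ and $0<\gamma\le1$,
\[
\int_{\{\mathcal Mf\le1\}}N_\gamma\big(F^{(0)}(x,\cdot)-F(x,\cdot)\big)\,dx\lesssim_\alpha\gamma^{-1-2\alpha}\m .
\]
\end{proposition}

\begin{proof}
Let $E=F^{(\alpha)}$. For $\beta\in\{1,k\}$, the Beta integral gives
\begin{equation}\label{eq:beta}
F^{(\beta)}(s)=\int_0^\infty E(s-u)\,\theta_\beta(u)\,du,
\end{equation}
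where $\theta_\beta$ is the probability density proportional to $e^{-u(n+2\alpha+2)/\nu}(1-e^{-2u/\nu})^{\beta-\alpha-1}$. For large $n$, we have $\int_u^\infty\theta_\beta\lesssim e^{-4u/5}$. Hence
\begin{equation}\label{eq:poinc}
|E-F^{(\beta)}|(s)\lesssim\int_0^\infty|DE(s-u)|\,e^{-4u/5}\,du .
\end{equation}

\emph{Step 1: a weighted energy estimate.} Let $W(s)=\int_2^3G(s+u)^{-4/3}du$. Since $a\ge-1$, we have $W\lesssim G^{-4/3}$ and $W(s)\le e^{4u/3}W(s-u)$ for $u\ge0$. Put
\[
\mathcal Q=(DE)^2+\delta|\nabla E|^2+(E-F)^2,\qquad\mathcal R=\iint\big(|DW|+\sqrt\delta\,|\nabla W|\big)\mathcal Q\,dx\,ds .
\]
Let $Y_1,Y_2,Y_3$ be the integrals of the three terms of $\mathcal Q$ against $W\,dx\,ds$. Since $\alpha>1/2$, the integral $\int\mathcal Q\,dx$ decays exponentially as $s\to\pm\infty$. So these quantities are finite and there are no boundary terms below.

Multiply \eqref{eq:darboux} by $W\,DE$, and separately by $W(E-F)$, and integrate by parts. Using $D\delta=2\delta/\nu$ and \eqref{eq:energy}, we get
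\[
Y_1\lesssim\mathcal R+Y_2/\nu,\qquad Y_2\lesssim Y_1+Y_3+\mathcal R+\m .
\]
Also $Y_3\lesssim Y_1$, by \eqref{eq:poinc} and Minkowski's inequality, because $2/3<4/5$. For large $n$ it follows that $Y_1+Y_2+Y_3\lesssim\mathcal R+\m$.

For every $\epsilon>0$,
\[
|DW|+\sqrt\delta\,|\nabla W|\lesssim\epsilon W+\epsilon^{-1}\int_2^3\big(G^{-4/3}(a^2+b)\big)(s+u)\,du .
\]
The kernels of $DE$, $\sqrt\delta\nabla E$ and $E-F$ are $\lesssim(z^{\alpha-1}+z^k)\one_{\{z>0\}}/(\omega_nr^n)$. Here $z$ is nondecreasing in $s$, and $Dz\ge1$ where $0<z\le1$. By Minkowski's integral inequality, $\int_{s-3}^{s-2}\mathcal Q\lesssim_\alpha F(s)^2$. Therefore \eqref{eq:energy} gives $\mathcal R\lesssim\epsilon(Y_1+Y_2+Y_3)+C_\alpha\m/\epsilon$. Taking $\epsilon$ small, we obtain $Y_1\lesssim_\alpha\m$. Since $W\gtrsim1$ where $\mathcal Mf\le1$,
\begin{equation}\label{eq:S}
\int_{\{\mathcal Mf\le1\}}S(x)^2\,dx\lesssim_\alpha\m,\qquad\text{where }\ S(x)=\|DE(x,\cdot)\|_{L^2(ds)} .
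\end{equation}

\emph{Step 2: falls at a fixed point.} Fix $x$ with $\mathcal Mf(x)\le1$. By \eqref{eq:rec},
\[
\psi:=F^{(0)}-F=\frac\nu{n+2}DF^{(1)}+(F^{(1)}-F).
\]
The density $\theta_1$ is decreasing and is $O(u^{-\alpha})$ on $(0,1]$. So \eqref{eq:beta} and \eqref{eq:poinc} give
\[
\|\psi\|_2\lesssim S,\qquad\|\psi(\cdot+h)-\psi\|_2\lesssim_\alpha h^{1-\alpha}S\quad(0<h\le1).
\]
Let $\psi_h(s)=\frac1h\int_s^{s+h}\psi$. The squared $2$-variation of a function $\varphi$ is at most $4\int|\varphi\varphi'|$, as one sees by considering $\varphi|\varphi|$. Apply this to $\psi_1$ and to the differences $\psi_h-\psi_{2h}$, and sum. For dyadic $h\le1$, it follows that $\psi_h$ has $2$-variation $\lesssim_\alpha h^{1/2-\alpha}S$.

Since $DF^{(0)}\ge-F^{(0)}\ge-1$ and $DF\le F^{(k-1)}\le1$, we have $D\psi\ge-2$. Take a dyadic $h\in(\gamma/16,\gamma/8]$. A fall of $\psi$ of size $\gamma$ on $[s_1,s_2)$ then gives a fall of $\psi_h$ of size $\gamma/2$ on $[s_1,s_2-h)$. Thus $N_\gamma(\psi)\lesssim_\alpha\gamma^{-1-2\alpha}S^2$, and \eqref{eq:S} completes the proof.
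\end{proof}

\section{Proof of the Main Result}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For each fixed $n$ and $\rho>2$, the operator $\mathcal V_\rho$ is of weak type $(1,1)$ by \cite[Theorem 2]{MTX}. So we may assume that $n\ge n_0$. The operator is subadditive and is lower semicontinuous under pointwise convergence of the averages. We may therefore also assume that $0\le f\in C_c^\infty(\R^n)$.

If $\mathcal Mf(x)>1$, then $\sup_rF(x,r)\gtrsim1$ by \eqref{eq:dom}. Since $F(x,r)\to0$ as $r\to\infty$, the function $\min\{F(x,\cdot),1\}$ has a fall of size $\gtrsim1$. Theorem \ref{thm:falls} gives $|\{\mathcal Mf>1\}|\lesssim\m$, which is \eqref{eq:max}.

Choose $\alpha\in(\frac12,1)$ with $1+2\alpha<\rho$. Where $\mathcal Mf\le1$, both $F$ and $F^{(0)}$ take values in $[0,1]$, and
\[
N_\gamma(F^{(0)})\le N_{\gamma/2}(F)+N_{\gamma/2}(F^{(0)}-F).
\]
By Theorem \ref{thm:falls} and Proposition \ref{prop:balls},
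\begin{equation}\label{eq:final}
\int_{\{\mathcal Mf\le1\}}N_\gamma(F^{(0)})\,dx\lesssim_\alpha\gamma^{-1-2\alpha}\m\qquad(0<\gamma\le1).
\end{equation}

Let $\gamma=2^{-i}$. An increment of $F^{(0)}$ of modulus larger than $2\gamma$ crosses a band $[j\gamma,(j+1)\gamma]\subset[0,1]$. Each band has at most one more upcrossing than it has downcrossings. By continuity, the downcrossings of all the bands can be realized on disjoint intervals. So any sequence of radii has at most $2N_\gamma(F^{(0)})+1/\gamma$ such increments. Summing over $i$, we obtain
\[
(\mathcal V_\rho f)^\rho\lesssim_\rho1+\sum_{i\ge1}2^{-i\rho}N_{2^{-i}}(F^{(0)})\qquad\text{on }\{\mathcal Mf\le1\}.
\]
By \eqref{eq:final}, the integral of the last sum over this set is $\lesssim_\rho\m$. Chebyshev's inequality and \eqref{eq:max} give $|\{\mathcal V_\rho f>C_\rho\}|\lesssim_\rho\|f\|_1$. Applying this to the positive multiples of $f$ proves the theorem.
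\end{proof}

\section*{Artificial Intelligence Statement}
This paper was produced by an AI model. Its proofs have not been independently refereed or formally verified.

\end{document}
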